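\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\E{\mathcal E}
\def\N{\mathcal N}
\def\D{\mathcal D}
\def\HH{\mathcal H}
\def\I{\mathcal I}
\def\K{\mathcal K}
\def\Ro{\mathcal R}
\def\LL{\mathfrak L}
\def\pa{\partial}
\def\e{\varepsilon}
\def\l{\lambda}
\def\td{\tilde\delta}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{Nonlinear stability of all self-similar expanding Goldreich--Weber stars with a physical vacuum boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

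\begin{abstract}
We prove that every self-similar expanding Goldreich--Weber solution of the mass-critical Euler--Poisson system that has a physical vacuum boundary is asymptotically stable under zero-energy perturbations. The perturbations need not be symmetric or irrotational, and the expansion parameter need not be small. In similarity variables they decay like $t^{-1/6}$, and this rate is optimal. Nearby stars of positive energy expand linearly, while those of negative energy reach a maximal size and contract. Stability fails for the limiting profile, whose surface is in free fall.
\end{abstract}

\tableofcontents

\section{Introduction}
A Newtonian gaseous star with density $\rho$, velocity $\mathbf u$ and pressure $\rho^{4/3}$ obeys the Euler--Poisson system
\begin{equation}\label{EP}
\pa_t\rho+\dv(\rho\mathbf u)=0,\qquad
\rho(\pa_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla\rho^{4/3}=\rho\nabla\K\rho
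\qquad\text{in }\Omega(t)=\{\rho>0\},
\end{equation}
where $\K\rho=\rho*|x|^{-1}$. The density vanishes on $\pa\Omega(t)$, which moves with the gas. Mass, momentum and the energy
\[
E=\int\Big(\tfrac12\rho|\mathbf u|^2+3\rho^{4/3}-\tfrac12\rho\K\rho\Big)dx
\]
are conserved. The exponent $\frac43$ is mass-critical: dilating space by $\l$ and time by $\l^{3/2}$, at fixed mass, maps solutions to solutions.

\subsection{Special expanding solutions}
Let $B$ be the unit ball of $\R^3$ and fix $\delta<0$. We write $a=-\delta$ and $\beta=\sqrt{2a}$. A \emph{profile} is a radial function $w\in C^\infty(\bar B)$ with
\begin{equation}\label{LE}
\Delta w+\pi w^3=\tfrac34a,\qquad w>0\ \text{ in }B,\qquad w=0\ \text{ on }\pa B.
\end{equation}
Each profile generates the self-similar, zero-energy solution of Goldreich and Weber \cite{GW},
\begin{equation}\label{GWstar}
\bar\rho=\bar\l^{-3}w^3(x/\bar\l),\qquad \bar{\mathbf u}=\frac{\bar\l_t}{\bar\l}x,\qquad \bar\l(t)=\big(1+\tfrac32\beta t\big)^{2/3}.
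\end{equation}
The profiles form a family indexed by $\delta^*\le\delta<0$, see \cite{GW,Ma,FL}. It starts from the Lane--Emden star and ends at a profile with $w'(1)=0$, whose surface is in free fall. The other members satisfy the \emph{physical vacuum condition} $w'(1)<0$. Our proofs use only \eqref{LE}, and not this parametrization.

\subsection{Main results}
Had\v zi\'c and Jang \cite{HJ} proved that \eqref{GWstar} is stable under radial zero-energy perturbations when $|\delta|$ is sufficiently small. Had\v zi\'c, Jang and Lam \cite{HJL} removed the symmetry assumption for irrotational perturbations, again with $\delta$ close to zero (see also the recent account in \cite{CL}). We remove both remaining restrictions and determine the rate of decay.

\begin{theorem}[Stability of self-similar expansion -- \emph{informal statement}]
The star \eqref{GWstar} is asymptotically stable under zero-energy perturbations if and only if $w'(1)<0$. In that case the perturbations may have vorticity and need no symmetry. In similarity variables they decay like $t^{-1/6}$, and in general no faster.
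\end{theorem}

We also describe the motion when the energy does not vanish.

\begin{theorem}[Zero energy is a threshold -- \emph{informal statement}]
Let $w'(1)<0$. There is one neighborhood of the data of \eqref{GWstar} in which the sign of the energy, measured in the center-of-mass frame, decides the motion. The star expands like $t$ if $E>0$ and like $t^{2/3}$ if $E=0$. If $E<0$, it reaches a size comparable to $|E|^{-1}$ and then contracts.
\end{theorem}

The precise statements are Theorems \ref{T:main} and \ref{T:opt}.

\section{Lagrangian formulation}
\subsection{Physical vacuum and local-in-time well-posedness}
We set
\[
\|f\|_k^2=\int_Bw^k|f|^2,\quad \|f\|=\|f\|_3,\quad \la f,g\ra=\int_Bw^3f\cdot g,\quad M=\int_Bw^3,\quad \I=\|x\|^2 .
\]
As in \cite{HJ,HJL}, a star of mass $M$ is described by a flow map $\eta(t):\bar B\to\overline{\Omega(t)}$ with $(\rho\circ\eta)\det\nabla\eta=w^3$ and $\eta_t=\mathbf u\circ\eta$. For matrices $\mathsf M$ and matrix fields $\mathsf T$ let
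\[
W(\mathsf M)=3(\det\mathsf M)^{-1/3},\qquad (\LL_n\mathsf T)_i=w^{-3-n}\pa_k(w^{4+n}\mathsf T^k_i).
\]
System \eqref{EP} becomes
\begin{equation}\label{Lag}
\eta_{tt}+P[\eta]+G[\eta]=0,
\end{equation}
where, with $\mathsf k(z)=z/|z|^3$,
\[
P[\eta]=-\LL_0W'(\nabla\eta)=(4\nabla\rho^{1/3})\circ\eta,\qquad
G[\eta](x)=\int_B\mathsf k(\eta(x)-\eta(y))w^3(y)\,dy=-(\nabla\K\rho)\circ\eta .
\]
By classical potential theory, $G[\eta]\in C^\infty(\bar B)$ if $\eta$ is a smooth embedding of $\bar B$. The energy is $E=\frac12\|\eta_t\|^2+U(\eta)$, with
\[
U(\eta)=\int_B w^4W(\nabla\eta)-\frac12\iint\frac{w^3(x)w^3(y)}{|\eta(x)-\eta(y)|},\qquad U'(\eta)u=\la P[\eta]+G[\eta],u\ra .
\]
The functional $U$ is homogeneous of degree $-1$. It is smooth near the identity in $C^1(\bar B)$, and there $|U^{(p)}[u_1,\dots,u_p]|\lesssim\prod\|\nabla u_i\|_\infty$. Equation \eqref{LE} is equivalent to $P[x]+G[x]=ax$, so that $U(x)=-a\I$.

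Put $\{f,g\}_{kl}=\pa_kf\cdot\pa_lg-\pa_lf\cdot\pa_kg$. Since $P$ and $G$ are Eulerian gradients,
\begin{equation}\label{grad}
\{P[\eta],\eta\}=\{G[\eta],\eta\}=0 .
\end{equation}
Hence the vorticity $\{\eta_t,\eta\}$ is conserved.

From now on $w'(1)<0$, unless we say otherwise. Let $\Ro=(\Ro_1,\Ro_2,\Ro_3)$ be the Lie derivatives along the rotations about the axes. On vector fields, $\Ro_jf=(e_j\times x)\cdot\nabla f-e_j\times f$. These operators commute with $\nabla$, with contractions and with multiplication by radial functions, and $\Ro x=0$. We call $D=\nabla^n\Ro^m$ a derivative of order $|D|=n+m$, and define
\[
\|f\|_{\X^j}^2=\sum_{n+m\le j}\|\nabla^n\Ro^mf\|_{3+n}^2,\qquad
\|f\|_{\Y^j}^2=\sum_{n+m\le j}\|\nabla^n\Ro^mf\|_{4+n}^2 .
\]
Note that $\|\nabla f\|_{\Y^{j-1}}\le\|f\|_{\X^j}$. For a displacement $\theta$ and a velocity $V$ set
\[
\N_N=\|V\|_{\X^N}+\|\nabla\theta\|_{\Y^N}+\|\theta\|,\qquad K_N=\|\theta\|_{\X^{N-1}}+\|V\|_{\X^{N-1}} .
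\]
By Lemma \ref{L:interp}, $K_N\lesssim\N_{N-1}\lesssim K_{N+1}$. By Lemma \ref{L:embed}, $K_{32}$ controls the $C^{10}$ norms of $\theta$ and $V$. A solution is called \emph{smooth} if $\eta\in C^2_tC^\infty_x\cap C^3_tC^0_x$. The letter $\e_0$ denotes a small absolute constant.

\begin{proposition}\label{P:local}
Let $\eta_0,\eta_1\in C^\infty(\bar B)$ and $\|\nabla\eta_0-I\|_\infty\le\e_0/2$. Then \eqref{Lag} has a unique smooth solution with data $(\eta_0,\eta_1)$ on an interval $[0,T]$. The time $T>0$ depends only on $w$ and on an upper bound for $\N_{32}(\eta_0-x,\eta_1)+\|\{\eta_1,\eta_0\}\|_{\Y^{32}}$.
\end{proposition}

Local existence of this type is known, see \cite{GL,HJ2,HJL}. Section \ref{S:local} proves the form that we need.

\subsection{Nonlinear stability in similarity variables}
After a Galilean transformation we may assume that
\begin{equation}\label{center}
\int_Bw^3\eta_0=\int_Bw^3\eta_1=0 .
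\end{equation}
We measure the size of the star by its own moment of inertia, and set
\[
\l=\frac{\|\eta\|}{\|x\|},\qquad s=\int_0^t\l^{-3/2}dt',\qquad \xi=\frac\eta\l=x+\theta,\qquad V=\xi_s,\qquad b=\frac{\l_s}\l .
\]
Then $\eta_t=\l^{-1/2}(V+b\xi)$, and \eqref{Lag} becomes
\begin{equation}\label{main}
V_s+\tfrac b2V+\td\xi+P[\xi]+G[\xi]=0,\qquad \td:=b_s-\tfrac12b^2 .
\end{equation}
By construction,
\begin{equation}\label{constr}
\|\xi\|^2=\I,\qquad \la\xi,V\ra=0,\qquad \int_Bw^3\xi=\int_Bw^3V=0 .
\end{equation}
Testing \eqref{main} with $\xi$ and using conservation of energy, we find
\begin{equation}\label{mod}
\I\td=\|V\|^2+U(\xi),\qquad \tfrac12\I b^2=\l E-U(\xi)-\tfrac12\|V\|^2,\qquad \I b_s=\l E+\tfrac12\|V\|^2 .
\end{equation}
The rescaled vorticity $\omega=\{V,\xi\}$ satisfies
\begin{equation}\label{kelvin}
\omega(s)=(\l(0)/\l(s))^{1/2}\omega(0).
\end{equation}
The star \eqref{GWstar} is the steady state $\xi=x$, $b=\beta$, $\td=\delta$.

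\begin{theorem}[Nonlinear stability]\label{T:main}
Let $w$ be any profile with $w'(1)<0$, and let $\alpha\in(0,1)$. There are $\e_*,C>0$ with the following property. Suppose that $\eta_0,\eta_1\in C^\infty(\bar B)$ satisfy \eqref{center} and
\[
\|\eta_0-x\|_{H^{35}(B)}+\|\eta_1-\beta x\|_{H^{35}(B)}\le\e\le\e_* .
\]
Then \eqref{Lag} has a unique smooth solution on the time interval given below, and on this interval $\|\xi-x\|_{C^{10}}+\|V\|_{C^{10}}\le C\e$.
\begin{enumerate}
\item[(i)] If $E=0$, the solution exists for all $t\ge0$. As $t\to\infty$ we have $b\to\beta$, $\l/\bar\l\to1$ and $(\xi,V)\to(\xi_\infty,0)$ in $C^{10}$, where $\xi_\infty$ is a diffeomorphism of $\bar B$ that preserves the measure $w^3dx$. Moreover,
\begin{equation}\label{rate}
\|\xi-\xi_\infty\|+\|V\|+\|V_s\|\le C\e(1+t)^{-1/6}.
\end{equation}
\item[(ii)] If $E>0$, the solution exists for all $t\ge0$. As $t\to\infty$, $\l_t\to\sqrt{2E/\I}$ and $\xi$ converges in $C^{10}$.
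\item[(iii)] If $E<0$, there are $0<t_1<T$ such that the solution exists on $[0,T]$, $\l$ increases on $[0,t_1]$ and decreases on $[t_1,T]$, and
\[
\big|\l(t_1)|E|-a\I\big|\le C\e,\qquad \l(T)=\alpha\l(t_1).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In case (i) the map $\xi_\infty$ only relabels the particles. Thus $\l^3\rho(t,\l y)\to w^3(y)$ uniformly, $\l^{-1}\Omega(t)\to B$, and $\l^{1/2}\mathbf u(t,\l y)-\beta y\to0$ uniformly on $\l^{-1}\Omega(t)$.
\end{remark}

\begin{theorem}[Optimality]\label{T:opt}
\begin{enumerate}
\item[(i)] For every profile with $w'(1)<0$ there are data as in Theorem \ref{T:main}(i), with $\e$ arbitrarily small, such that $\limsup_{t\to\infty}t^{1/6}(\|V\|+\|V_s\|)>0$.
\item[(ii)] Let $w$ be a profile with $w'(1)=0$. There are radial zero-energy data, arbitrarily close to $(x,\beta x)$ in $C^\infty(\bar B)$, for which no global radial smooth solution satisfies $\|\xi-x\|_{C^1}\le\frac12$ for all $t$.
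\end{enumerate}
\end{theorem}

\begin{remark}
We have not tried to lower the number of derivatives, and the norm in which the data are small is stronger than those of \cite{HJ,HJL}. In case (iii) we do not follow the contraction up to a singularity. The linearly expanding Goldreich--Weber stars are known to be stable \cite{HJ,HJL}. What is new in (ii) is that $\e_*$ does not shrink as $E\to0$.
\end{remark}

\subsection{Comments and methodology}
In \cite{HJ} the spectral gap is obtained by perturbing off $\delta=0$. Goldreich and Weber \cite{GW} computed low-order modes along the family numerically and found them stable, and the exponent $\frac16$ appears in their mode analysis. We prove an explicit gap for all profiles and all spherical harmonics (Lemma \ref{L:gap}). The starting point is the reduction to a quadratic form in the density, as in \cite{LZ,HJL}. The new ingredients are three pointwise inequalities for the profile, which allow us to solve the resulting Riccati inequalities explicitly. The gap $\frac2{15}a$ exceeds the critical damping value $\frac{\beta^2}{16}=\frac a8$, and this gives the sharp rate.

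Normalizing by the moment of inertia is borrowed from celestial mechanics \cite{Mc}. It removes the unstable dilation mode exactly, and leaves the energy to act only through the damping coefficient $b$.

In the presence of vorticity the displacement $\theta$ need not decay, and we do not ask it to. We prove decay of $V$ in $L^2(w^3)$ from the time-differentiated equation. We allow the top norm to grow at an arbitrarily small exponential rate, and we interpolate. This is a two-tier scheme in the spirit of Guo and Tice \cite{GT}. The weighted norms and the separate treatment of the curl come from Jang and Masmoudi \cite{JM} and Coutand and Shkoller \cite{CS}. The estimate of gravity by tangential derivatives and a div--curl system follows \cite{HJ2,HJL}.

Section \ref{S:high} contains the high-order estimates and the local theory. Section \ref{S:stab} proves Theorems \ref{T:main} and \ref{T:opt}. The appendices contain the spectral gap and the weighted inequalities.

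\section{High-order energy estimates}\label{S:high}
Throughout this section $N\ge32$, all functions are smooth, and $\|\nabla\theta\|_\infty\le\e_0$. We abbreviate $K=K_N$ and $\N=\N_N$. Constants may depend on $w$ and $N$, and $\Lambda$ denotes a constant that may also increase with $K$. We write $b_-=\max(-b,0)$.

\begin{theorem}[High-order energy estimate]\label{T:high}
For every $\nu>0$ there are $K_*,C>0$ and a functional $\E(\theta,V)$, comparable to $\N^2$, such that smooth solutions of \eqref{main}--\eqref{mod} satisfy
\[
\E_s\le(\nu+b_-)\E+C\E^{1/2}\big(\|\theta\|+\|\omega\|_{\Y^N}\big)\qquad\text{whenever }K\le K_* .
\]
\end{theorem}

\subsection{Estimates for the gravitational force}
\begin{lemma}\label{L:grav}
Let $g=G[\xi]-G[x]$. Then $\|g\|_{\X^{21}}\le\Lambda K$, and for every $h\in(0,1]$
\[
\|g\|_{\X^N}\le\Lambda\big(h\|\nabla\theta\|_{\Y^N}+C_h\|\theta\|\big).
\]
\end{lemma}

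\begin{proof}
Put $S_j=h\|\nabla\theta\|_{\Y^j}+h^{-3}\|\theta\|_{\X^j}$ for $j\le N$.

\emph{Step 1: tangential derivatives.} Write $[f]=f(x)-f(y)$ and $\mathcal Tf(x)=\int_B|[f]|\,|x-y|^{-3}w^3(y)\,dy$. We claim that
\begin{equation}\label{Tbound}
\|\mathcal Tf\|\lesssim h\|\nabla f\|_4+h^{-3}\|f\| .
\end{equation}
The region $|x-y|>h$ gives the second term. For the rest, let $z=x+t(y-x)$ with $0<t<1$. Since $w$ is comparable to the concave function $1-|x|^2$, we have $w(z)\gtrsim(1-t)w(x)+tw(y)$. Treating $t\le\frac12$ and $t\ge\frac12$ separately, we get $w(x)^{3/2}w(y)^3\lesssim t^{-1/2}w(z)^2$. The contribution of $|x-y|\le h$ to $w^{3/2}\mathcal Tf(x)$ is therefore at most a constant times
\[
\int_0^1t^{-1/2}\int_{|\zeta|\le h}|\zeta|^{-2}\big(1_Bw^2|\nabla f|\big)(x+t\zeta)\,d\zeta\,dt .
\]
Minkowski's inequality gives \eqref{Tbound}.

The mean value theorem gives $|g|\lesssim \mathcal T\theta$. The map $\xi\mapsto G[\xi]$ commutes with pull-back by rotations. Hence, for $1\le m\le N$, $\Ro^mg$ is a sum of terms
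\[
\int_B\mathsf k^{(p)}([\xi])\big([\Ro^{m_1}\theta],\dots,[\Ro^{m_p}\theta]\big)w^3(y)\,dy,\qquad m_i\ge1,\quad\sum m_i=m .
\]
All factors but one have $m_i\le N/2$, and by Lemma \ref{L:embed} they are $O(K|x-y|)$. Since $|\mathsf k^{(p)}([\xi])|\lesssim|x-y|^{-2-p}$, we obtain
\begin{equation}\label{tang}
\|\Ro^mg\|\le\Lambda S_m,\qquad0\le m\le N .
\end{equation}

\emph{Step 2: the other derivatives.} The Eulerian divergence of $G[\xi]$ is $4\pi w^3/\det\nabla\xi$, and its Eulerian curl vanishes. Subtracting the same equations for $G[x]$, we get
\[
(\dv g,\curl g)=\Gamma_1(\nabla\theta)\nabla g+\Gamma_2(x,\nabla\theta),
\]
where $\Gamma_1,\Gamma_2$ are smooth, equivariant under rotations, and vanish when $\nabla\theta=0$. Let $n\ge1$, $j=n+m\le N$ and $D=\nabla^{n-1}\Ro^m$. Apply Lemma \ref{L:hodge} to $Dg$ with weight $w^{3+n}$. The term $\Gamma_1\nabla Dg$ is absorbed because $\e_0$ is small, so
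\[
\|\nabla^n\Ro^mg\|_{3+n}\lesssim\|\nabla^{n-1}\Ro^{m+1}g\|_{2+n}+\|g\|_{\X^{j-1}}+\|D\Gamma_2\|_{3+n}+\|[D,\Gamma_1]\nabla g\|_{3+n}.
\]
By \eqref{prod}, the third term is at most $\Lambda\|\theta\|_{\X^j}$. The commutator is a sum of products of a bounded function, some factors $D_i\nabla\theta$, and one factor $D'\nabla g$ with $|D'|\le j-2$. The total order is $j-1$. There are two cases.
\begin{itemize}
\item If all $|D_i|\le N-12$, then \eqref{prod} bounds the product by $\Lambda\|g\|_{\X^{j-1}}$.
\item Otherwise one $D_i$ has order at least $N-11$, and all other factors have order at most $10$. Then \eqref{prod} gives the bound $\Lambda\|\theta\|_{\X^j}\|g\|_{\X^{21}}$.
\end{itemize}
For $j\le21$ only the first case occurs. Induction on $j$, and on $n$ for fixed $j$ starting from \eqref{tang}, gives $\|g\|_{\X^{21}}\le\Lambda S_{21}$. With $h=1$ this is at most $\Lambda K$. The same induction now continues to $\|g\|_{\X^N}\le\Lambda S_N$. Finally, Lemma \ref{L:interp} gives $\|\theta\|_{\X^N}\le h^4\|\nabla\theta\|_{\Y^N}+C_h\|\theta\|$.
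\end{proof}

\subsection{Nonlinear energy estimates}
For $u=\nabla^n\Ro^m\theta$ define
\[
e_{n,m}=\tfrac12\|\nabla^n\Ro^mV\|_{3+n}^2+\tfrac12\int_Bw^{4+n}W''(\nabla\xi)[\nabla u,\nabla u]+\|\{u,\xi\}\|_{4+n}^2,
\]
with summation over the indices of the derivatives. We have $W''(I)[\mathsf M,\mathsf M]=\tr\mathsf M^2+\frac13(\tr\mathsf M)^2$ and $\tr\mathsf M^2=|\mathsf M|^2-\frac12|\mathsf M-\mathsf M^T|^2$. So for small $\e_0$ the last two terms of $e_{n,m}$ together are comparable to $\|\nabla u\|_{4+n}^2$. For $\kappa\in(0,1]$ the functional
\[
\E=\|\theta\|^2+\sum_{n+m\le N}\kappa^ne_{n,m}
\]
is therefore comparable to $\N^2$.

\begin{proposition}\label{P:press}
Suppose that $\theta_s=V$ and $V_s+\frac b2V+P[\xi]-P[x]=f$, where $b=b(s)$. Then, with $\omega=\{V,\xi\}$,
\[
\E_s\le(C_1\kappa^{1/2}+b_-+\Lambda K)\E+C\E^{1/2}\big(\|f\|_{\X^N}+\|\omega\|_{\Y^N}+\|\theta\|\big).
\]
Here $C$ and $\Lambda$ may depend on $\kappa$, but $C_1$ does not.
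\end{proposition}

\begin{proof}
Let $D=\nabla^n\Ro^m$, $u=D\theta$ and $\mathsf T=W'(\nabla\xi)-W'(I)$, so that $P[\xi]-P[x]=-\LL_0\mathsf T$. The operator $\Ro$ commutes with $\LL_0$, and
\[
\pa_j\LL_n\mathsf T=\LL_{n+1}\pa_j\mathsf T+\frac{w'}r(x_j\pa_k-x_k\pa_j)\mathsf T^k+(4+n)(\pa_j\pa_kw)\mathsf T^k .
\]
The last two terms are combinations of $\Ro\mathsf T$ and $\mathsf T$ with smooth coefficients. By iteration,
\[
D\LL_0\mathsf T=\LL_nD\mathsf T+R_1,
\]
where $R_1$ is a combination, with smooth coefficients, of terms $\nabla^{n'}\Ro^{m'}\mathsf T$ with $n'<n$ and $n'+m'\le N$. For $|D|\ge1$, the equivariance of $W'$ and the chain rule give
\[
D\mathsf T=W''(\nabla\xi)\nabla u+R_2 .
\]
Here $R_2$ is a sum of terms $W^{(p+1)}(\nabla\xi)[D_1\nabla\theta,\dots,D_p\nabla\theta]$ with $p\ge2$, $|D_i|\ge1$ and $\sum|D_i|=|D|$. For $|D|=0$ we use the same formula with $R_2=\mathsf T-W''(\nabla\xi)\nabla\theta$, which is quadratic in $\nabla\theta$.

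In each term of $R_2$ and $\nabla R_2$, every factor has order at most $N$. All factors but one have order at most $(N+1)/2\le N-12$. Lemma \ref{L:hardy} and \eqref{prod} give
\[
\|\LL_nR_2\|_{3+n}\lesssim\|\nabla R_2\|_{5+n}+\|R_2\|_{5+n}\le\Lambda K\N .
\]
The same expansion, applied to the terms of $R_1$, gives
\[
\|R_1\|_{3+n}\lesssim\sum_{n'<n,\ n'+m'\le N}e_{n',m'}^{1/2}+\Lambda K\N .
\]
The differentiated equation is
\[
u_{ss}+\tfrac b2u_s-\LL_n\big(W''(\nabla\xi)\nabla u\big)=Df+R_1+\LL_nR_2 .
\]
Multiply by $w^{3+n}u_s$ and integrate by parts. There is no boundary term. We obtain the derivative of the first two terms of $e_{n,m}$, up to $\frac12\int w^{4+n}W'''[\nabla V,\nabla u,\nabla u]=O(K\N^2)$.

For the third term of $e_{n,m}$, the Leibniz rule and $\Ro x=0$ show that
\[
\pa_s\{u,\xi\}-D\omega=\{u,V\}-\sum\{D'V,D''\theta\},\qquad |D'|+|D''|=|D|,\quad|D''|\ge1 .
\]
Since $\|\nabla V\|_{\Y^{N-1}}\le\N$, \eqref{prod} bounds the right side by $CK\N$ in $\|\cdot\|_{4+n}$.

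Now multiply by $\kappa^n$ and sum. The linear part of $R_1$ contributes terms $\kappa^ne_{n,m}^{1/2}e_{n',m'}^{1/2}\le\kappa^{1/2}\E$, because $n'<n$. The damping contributes at most $b_-\E$, and $\pa_s\|\theta\|^2\le2\|\theta\|\|V\|$.
\end{proof}

\subsection{Proof of Theorem \ref{T:high}}
Equation \eqref{main} has the form required in Proposition \ref{P:press}, with
\[
f=-\td\theta-(\td+a)x-g .
\]
By \eqref{mod}, $|\td+a|\lesssim\|V\|^2+\|\nabla\theta\|_\infty$. For $K\le1$, Lemmas \ref{L:grav} and \ref{L:interp} give $\|f\|_{\X^N}\lesssim(h+K)\N+C_h\|\theta\|$. Choose first $\kappa$, and then $h$ and $K_*$, small in terms of $\nu$. \qed

\subsection{Proof of Proposition \ref{P:local}}\label{S:local}
We use two published results.

\emph{Uniqueness} \cite[Section 2]{LXZ}. Solutions of \eqref{EP} with $(\rho,\mathbf u)$ of class $C^1$ up to the boundary, $C^2$ initial boundary, and a physical vacuum are determined by their data.

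\emph{Existence without gravity} \cite{IT} (Theorems 2 and 4 of the arXiv version, applied at every order of regularity). Let $\rho^{1/3}$ and $\mathbf u$ be initially smooth up to the boundary of a smooth bounded domain, with $\rho>0$ inside and $\rho=0$, $\nabla\rho^{1/3}\ne0$ on the boundary. Then the Euler equations have a local solution of the same kind. It continues as long as the boundary stays uniformly embedded, $|\nabla\rho^{1/3}|$ stays bounded below on it, and $\|\rho^{1/3}\|_{C^2}+\|\mathbf u\|_{C^1}$ stays bounded.

In particular, a smooth solution of $\eta_{tt}+P[\eta]=0$ continues while $\|\nabla\eta-I\|_\infty\le\e_0$ and $\N_{32}(\eta-x,\eta_t)$ is bounded.

Fix a step $\tau>0$. Between consecutive multiples of $\tau$ solve $\eta_{tt}+P[\eta]=0$, and at each multiple replace $\eta_t$ by $\eta_t-\tau G[\eta]$. By \eqref{grad}, neither operation changes $\{\eta_t,\eta\}$. Let $\E_N$ be the functional above for $(\theta,V)=(\eta-x,\eta_t)$ and $\kappa=1$, and put $F_N=(1+\E_N)^{1/2}$. Between the jumps, Proposition \ref{P:press} with $b=0$ and $f=-P[x]$ gives $F_N'\le\Lambda F_N$, where $\Lambda$ now also depends on $\|\{\eta_1,\eta_0\}\|_{\Y^N}$. By Lemma \ref{L:grav}, each jump increases $F_N$ by at most $\tau\Lambda F_N$.

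Since $K_{32}\lesssim F_{32}$, there is a time $T>0$ with the stated dependence such that, for small $\tau$, the scheme is defined on $[0,T]$ with $F_{32}$ bounded and $\|\nabla\eta-I\|_\infty\le\e_0$. Since $K_N\lesssim F_{N-1}$, induction on $N$ and Gronwall's inequality bound every $F_N$ on the same interval, uniformly in $\tau$.

Thus $\eta$ and $\eta_t$ are bounded in every $C^k(\bar B)$, and their increments between times $t$ and $t'$ are $O(|t-t'|+\tau)$. A subsequence converges as $\tau\to0$, uniformly in $t$, in every $C^k(\bar B)$. The map $G$ is smooth from $C^1$ to $C^0$, so the jumps form Riemann sums for $\int G[\eta]\,dt$, and the limit solves \eqref{Lag}. Finally, $G[\eta]$ lies in $C^1_tC^0_x$ and is bounded in every $C^k_x$. This gives the stated regularity in time. \qed

\medskip
Rescaling turns the state at any time into the data $(\xi,V+b\xi)$. Together with \eqref{kelvin}, this gives a \emph{continuation criterion}: the solution extends past any finite time $t$ up to which $\N_{32}(\theta,V)$ is small and $\l$, $\l^{-1}$, $b$ are bounded.

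\section{Nonlinear stability of self-similar expanding solutions}\label{S:stab}
For a density perturbation $\sigma$ on $B$ define
\[
|\sigma|_w^2=\int_B\frac{\sigma^2}{w^2},\qquad Q(\sigma)=\tfrac43|\sigma|_w^2-\int_B\sigma\K\sigma,\qquad
\|\sigma\|_*=\sup\Big\{\int_B\sigma f:\ f\in C^\infty(\bar B),\ \|\nabla f\|\le1\Big\}.
\]

\begin{lemma}[Spectral gap]\label{L:gap}
Let $w$ be any profile. If $|\sigma|_w<\infty$ and $\int\sigma=\int\sigma x_i=\int\sigma|x|^2=0$ for $i=1,2,3$, then
\[
Q(\sigma)\ge\tfrac2{15}a\|\sigma\|_*^2\qquad\text{and}\qquad Q(\sigma)\ge c|\sigma|_w^2,
\]
where $c>0$ depends only on $w$.
\end{lemma}

The proof is in Appendix \ref{A:spec}.

\subsection{Decay of the low-order energy}
Consider data as in Theorem \ref{T:main}. At $s=0$ the quantities $\l-1$, $b-\beta$, $E$, $\N_{34}$ and $\|\omega\|_{\Y^{34}}$ are $O(\e)$. Let $K=K_{34}$, and let $\mu>0$ be a small constant. We work on an interval $[0,S]$ on which
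\begin{equation}\label{boot}
\l|E|\le\mu,\qquad K(s)+\int_0^s\|V\|_{\X^{33}}\,ds'\le\e^{1/2}.
\end{equation}
By \eqref{mod}, $b=\beta+O(\mu+K)$ there. In particular $b\ge\beta/2$, so
\begin{equation}\label{lam}
\l\gtrsim e^{\beta s/2},\qquad\int_0^S\l|E|\,ds\lesssim\mu .
\end{equation}
Define
\[
H=U''(\xi)[V,V]+\td\|V\|^2,\qquad \HH=\|V_s\|^2+\tfrac b2\la V_s,V\ra+H,\qquad \D=\|V\|^2+\|V_s\|^2 .
\]

\begin{lemma}[Energy coercivity]\label{L:coer}
If $\mu$ and $\e$ are small, then $\D\lesssim\HH+\e^2\l^{-1}$ on $[0,S]$.
\end{lemma}

\begin{proof}
\emph{Step 1: the Hessian.} Let $J=\det\nabla\xi$, $A=(\nabla\xi)^{-1}$ and $\sigma=-\dv(w^3AV)$. At fixed $s$, let $\varrho^\tau$ be the push-forward of $w^3dx$ by $\xi+\tau V$, and put $\Psi^\tau=4(\varrho^\tau)^{1/3}-\K\varrho^\tau+\td|y|^2/2$. Then
\[
\frac d{d\tau}\Big(U(\xi+\tau V)+\tfrac12\td\|\xi+\tau V\|^2\Big)=\la\nabla\Psi^\tau\circ(\xi+\tau V),V\ra .
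\]
At $\tau=0$ we have $(\pa_\tau\varrho)\circ\xi=\sigma/J$ and $\pa_\tau\Psi=\frac43\varrho^{-2/3}\pa_\tau\varrho-\K\pa_\tau\varrho$. Differentiating once more and integrating by parts, we get
\begin{equation}\label{hess}
H=\frac43\int_B\frac{\sigma^2}{J^{1/3}w^2}-\iint\frac{\sigma(x)\sigma(y)}{|\xi(x)-\xi(y)|}+\la(\nabla^2\Psi^0\circ\xi)V,V\ra .
\end{equation}
The force $\nabla\Psi^0\circ\xi=P[\xi]-P[x]+g+\td\theta+(\td+a)x$ is $O(K)$ in $C^1$, by Lemma \ref{L:grav}. Hence $\|V_s\|\lesssim K$ and
\[
H\ge Q(\sigma)-CK\big(|\sigma|_w^2+\|V\|^2\big).
\]
By \eqref{constr}, $\int\sigma=\int\sigma\xi_i=\int\sigma|\xi|^2=0$. So the moments of $\sigma$ against $x$ and $|x|^2$ are $O(K|\sigma|_w)$. Write $\sigma=\sigma_1-\dv(w^3(c_1+c_2x))$, with $c_1\in\R^3$ and $c_2\in\R$ of size $O(K|\sigma|_w)$, so that $\sigma_1$ satisfies the constraints of Lemma \ref{L:gap}. The correction is $O(K|\sigma|_w)$ in both $|\cdot|_w$ and $\|\cdot\|_*$. The two inequalities of that lemma give
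\begin{equation}\label{Hlow}
H\ge(1-CK)\tfrac2{15}a\|\sigma\|_*^2-CK\|V\|^2 .
\end{equation}

\emph{Step 2: the vorticity.} The curl of $(\nabla\xi)^TV$ is $\omega$. By \eqref{kelvin},
\[
(\nabla\xi)^TV=z+\nabla\varphi,\qquad z=(\l(0)/\l)^{1/2}\,(\nabla\xi)^TV\big|_{s=0},\qquad\|z\|\lesssim\e\l^{-1/2},
\]
for some smooth $\varphi$. Therefore
\[
\|V\|^2=\la AV,z\ra+\int_B\sigma\varphi\le C\|V\|\|z\|+\|\sigma\|_*\big((1+CK)\|V\|+\|z\|\big).
\]
Since $\|\sigma\|_*\lesssim\|V\|$, it follows that
\begin{equation}\label{Vup}
\|V\|\le(1+CK)\|\sigma\|_*+C\e\l^{-1/2}.
\end{equation}
Finally, $\HH=\|V_s+\frac b4V\|^2+H-\frac{b^2}{16}\|V\|^2$ and $\frac{b^2}{16}=\frac a8+O(\mu+K)$. As $\frac2{15}>\frac18$, the lemma follows from \eqref{Hlow} and \eqref{Vup}.
\end{proof}

\begin{proposition}\label{P:low}
If $\mu$ and $\e$ are small, then $\D\lesssim\e^2\l^{-1/2}$ on $[0,S]$.
\end{proposition}

\begin{proof}
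Differentiating \eqref{main}, we get, for every smooth $u$,
\[
\la V_{ss}+\tfrac b2V_s+(\tfrac12b_s+\td)V+\td_s\xi,u\ra+U''(\xi)[V,u]=0 .
\]
Take $u=V_s$ and $u=V$. Since $\la\xi,V\ra=0$ and $\la\xi,V_s\ra=-\|V\|^2$,
\begin{align}
\pa_s\big(\|V_s\|^2+H\big)&=-b\|V_s\|^2-b_s\la V,V_s\ra+3\td_s\|V\|^2+U'''(\xi)[V,V,V],\notag\\
\pa_s\la V_s,V\ra&=\|V_s\|^2-\tfrac b2\la V_s,V\ra-\tfrac12b_s\|V\|^2-H.\label{virial}
\end{align}
Combining these identities gives
\[
\HH_s+\tfrac b2\HH=-\tfrac12b_s\la V,V_s\ra+\big(3\td_s-\tfrac14bb_s\big)\|V\|^2+U'''(\xi)[V,V,V].
\]
By \eqref{mod} and \eqref{main}, $|b_s|\lesssim\l|E|+\|V\|^2$ and $\I\td_s=\la V,V_s\ra-\frac b2\|V\|^2=O(\|V\|)$. By Lemmas \ref{L:embed} and \ref{L:interp}, the last term is $O(\|\nabla V\|_\infty^3)=O(\|V\|^2\|V\|_{\X^{33}})$. Hence
\begin{equation}\label{almost}
\big|\pa_s(\l^{1/2}\HH)\big|\lesssim\big(\l|E|+\|V\|_{\X^{33}}\big)\l^{1/2}\D .
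\end{equation}
The coefficient on the right has a bounded integral, by \eqref{boot} and \eqref{lam}. Also $\HH(0)=O(\e^2)$. Lemma \ref{L:coer} and Gronwall's inequality finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Fix $\mu<\alpha a\I/2$ so small that the last subsection applies.

\emph{Step 1: the regime $\l|E|\le\mu$.} Assume \eqref{boot}. Proposition \ref{P:low} and \eqref{lam} give $\|V\|\lesssim\e e^{-\beta s/8}$, and hence $\|\theta\|\lesssim\e$. Let $\vartheta$ be the exponent of Lemma \ref{L:interp} for $j=33$, and let $\nu=\vartheta\beta/16$. Theorem \ref{T:high} with $N=34$ and \eqref{kelvin} give $\N_{34}\lesssim\e e^{\nu s}$. By interpolation,
\begin{equation}\label{mid}
\|V\|_{\X^{33}}\lesssim\|V\|^\vartheta\N_{34}^{1-\vartheta}\lesssim\e e^{-\nu s}.
\end{equation}
Since $\theta_s=V$, the left side of the second inequality in \eqref{boot} is $O(\e)$. For small $\e$ this improves that inequality. By continuity and the continuation criterion, the solution exists and satisfies \eqref{mid} and $K_{34}\lesssim\e$ as long as $\l|E|\le\mu$.

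\emph{Step 2: zero energy.} If $E=0$, Step 1 holds for all $s$. Since $(\l^{3/2})_t=\frac32b$, the solution is global in $t$, and $\l$ is comparable to $(1+t)^{2/3}$. By \eqref{mid}, $(\xi,V)\to(\xi_\infty,0)$ in $\X^{33}\subset C^{10}$. Proposition \ref{P:low} and $b\ge\beta/2$ give \eqref{rate}.

It remains to identify the density $\varrho_\infty$ of $\xi_\infty$. Passing to the limit in \eqref{main}, we see that $\varrho_\infty^{1/3}=\Psi_1$ on $\xi_\infty(B)$. Likewise $w=\Psi_0$ on $B$. Here
\[
4\Psi_1=c_1+\K\varrho_\infty-\tfrac12\td_\infty|y|^2,\qquad 4\Psi_0=c_0+\K w^3+\tfrac12a|y|^2,
\]
with constants $c_0,c_1$ and $\td_\infty=-a+O(\e)$. Extend both densities by zero and put $\sigma=\varrho_\infty-w^3$. Then $\sigma=O(\e)$ in $L^\infty$, so $\Psi_1-\Psi_0=O(\e)$ in $C^1$ on bounded sets.

Since $w'(1)<0$, both $\Psi_0$ and $\Psi_1$ decrease strictly along rays in a fixed shell around $\pa B$. This shell contains $\pa\xi_\infty(B)$, where $\Psi_1=0$. So on a fixed ball $B'\supset\bar B$ we have $\varrho_\infty=(\Psi_1)_+^3$ and $w^3=(\Psi_0)_+^3$. Consequently
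\[
\sigma=q\psi,\qquad\psi=4(\Psi_1-\Psi_0),\qquad q=\frac34\int_0^1\big(\Psi_0+t(\Psi_1-\Psi_0)\big)_+^2dt=\tfrac34w^2+O(\e).
\]
By \eqref{constr}, $\sigma$ is orthogonal to $1$, $y_i$ and $|y|^2$. Therefore $\int q\psi^2=\int\sigma\psi=\int\sigma\K\sigma$.

Let $\Pi_q$ be the orthogonal projection of $L^2(B')$ onto the complement of $\sqrt q\,\mathrm{span}\{1,y_i,|y|^2\}$, and let $T_q=\Pi_q\sqrt q\,\K\sqrt q\,\Pi_q\ge0$. We have shown that $f=\sqrt q\,\psi$ satisfies $\int f^2=\int fT_qf$. For $q=\frac34w^2$, Lemma \ref{L:gap} says that $T_q$ has norm less than $1$. Near this weight, $T_q$ depends continuously in norm on $\sqrt q\in L^\infty$. So $f=0$ for small $\e$, and $\varrho_\infty=w^3$.

Thus $\xi_\infty$ maps $\bar B$ onto itself and preserves $w^3dx$. In particular $U(\xi_\infty)=U(x)$. Now \eqref{mod} gives $b\to\beta$, and so $\l/\bar\l\to1$.

\emph{Step 3: nonzero energy.} If $E\ne0$, then $\l|E|=\mu$ at some finite $S_1$. There $b>0$ and $\N_{32}\lesssim K_{34}\lesssim\e$. Continue the solution as long as $\l|E|\ge\mu$ and $K_{32}\le\e^{1/2}$. We claim that on this interval $b_-$ is bounded, and that its length in $s$ is bounded, independently of $E$ and $\e$.

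If $E>0$, then $b^2\ge2\l E/\I$ by \eqref{mod}. So $b$ stays positive, and
\[
s-S_1=\int\frac{d\l}{b\l}\le\Big(\frac{\I}{2E}\Big)^{1/2}\int_{\mu/E}^\infty\l^{-3/2}d\l=\Big(\frac{2\I}\mu\Big)^{1/2}.
\]
If $E<0$, then \eqref{mod} gives $|b|\le2\beta$ and $b_s\le-\mu/(2\I)$. So $s-S_1\le8\beta\I/\mu$. This proves the claim.

Theorem \ref{T:high} with $N=32$ and $\nu=1$ now gives $\N_{32}\lesssim\e$, which improves the assumption on $K_{32}$. Since $\l_t=b\l^{-1/2}$, \eqref{mod} also shows that $\l$ and $b$ are bounded on bounded $t$-intervals. So the continuation criterion applies.

For $E>0$ the solution is therefore global in $t$. We have $\l\to\infty$ and $\l_t^2=b^2/\l\to2E/\I$. The map $\xi$ converges because $V$ is bounded in $C^{10}$ and the range of $s$ is bounded.

For $E<0$ we have $\l|E|\le2a\I$, so the interval is also finite in $t$. It can end only when $\l|E|$ returns to $\mu$. As $b$ is strictly decreasing on it, $b$ vanishes exactly once, at a time $t_1$. There $\l|E|=a\I+O(\e)$ by \eqref{mod}. Since $\mu<\alpha a\I/2$, the radius passes through $\alpha\l(t_1)$ on the way down. \qed

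\subsection{Proof of Theorem \ref{T:opt}}
(i) Let $\phi=\nabla(x_1x_2)$, $\eta_0=x$ and $\eta_1=b_0x+\e\phi$, where $b_0>0$ solves $b_0^2\I+\e^2\|\phi\|^2=2a\I$. These data satisfy \eqref{center}, have zero energy, and lie within $O(\e)$ of $(x,\beta x)$. At $s=0$ we have $V=\e\phi$ and $V_s+\frac b2V=-(\td+a)x=O(\e^2)$. Also $\|\dv(w^3\phi)\|_*\ge\|\phi\|$. By \eqref{Hlow}, $\HH(0)\ge c\e^2$.

By \eqref{almost}, \eqref{mid} and Proposition \ref{P:low}, $\l^{1/2}\HH$ changes by at most $C\e^3$. Hence $\l^{1/2}\HH\ge c\e^2/2$ for all $s$. On the other hand, \eqref{virial} gives
\[
\l^{1/2}\HH+\pa_s\big(\l^{1/2}\la V_s,V\ra\big)=O(\l^{1/2}\D).
\]
If $\l^{1/2}\D$ tended to zero, integration over $[s,s+1]$ would give a contradiction for large $s$. Since $\l^{1/4}$ is comparable to $(1+t)^{1/6}$, this proves (i).

(ii) Now $w$ and $\nabla w$ both vanish on $\pa B$, so $P[\eta]=0$ on $\pa B$ for every smooth $\eta$. Evaluating $P[x]+G[x]=ax$ there gives $M=a$. By Newton's theorem, the radius $R(t)$ of a radial solution obeys $R_{tt}=-a/R^2$.

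Take $\eta_0=x$ and $\eta_1=\beta\|x\|\zeta/\|\zeta\|$, where $\zeta=(1+\e|x|^2)x$. Then $E=0$ and $R_t(0)>\beta$. So $R_t^2-2a/R$ is a positive constant, and $R\ge ct$. If $\|\xi-x\|_{C^1}\le\frac12$ for all $t$, then $b$ is bounded by \eqref{mod}. This gives $R\le2\l\lesssim(1+t)^{2/3}$, a contradiction. \qed

\appendix
\section{Spectral properties of the linearized operator}\label{A:spec}
Here $w$ is any profile. We use the scale-invariant variables
\[
X=-\frac{rw'}w,\qquad Y=\pi r^2w^2,\qquad Z=\frac{3ar^2}{4w},
\]
which are a variant of the classical homology variables \cite{Ch}. By \eqref{LE},
\begin{equation}\label{XYZ}
rX'=X^2-X+Y-Z,\qquad rY'=2(1-X)Y,\qquad rZ'=(2+X)Z .
\end{equation}

\begin{lemma}\label{L:prof}
On $(0,1)$ we have
\begin{equation}\label{three}
Z\le\tfrac12X^2+\tfrac14Y,\qquad Z\le\tfrac12(X-1)^2+\tfrac14Y,\qquad Y<\tfrac74 .
\end{equation}
\end{lemma}

\begin{proof}
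Let $y=rw$. The functions
\[
\tfrac12w'^2-\tfrac34aw+\tfrac\pi4w^4\qquad\text{and}\qquad\tfrac12y'^2-\tfrac34ary+\tfrac\pi4y^4r^{-2}
\]
have derivatives $-2w'^2/r$ and $-\frac34ay-\frac\pi2y^4r^{-3}$. Both are nonnegative at $r=1$, and hence everywhere. These are the first two inequalities.

At $r=0$ the first function gives $\pi w(0)^3\ge3a$. So $w''(0)<0$, and $X>0$ for small $r$. Wherever $X=0$ or $X=1$ we have $Z\le Y/4$, and so $rX'=Y-Z>0$. Thus $X>0$ on $(0,1)$, and $X=1$ at exactly one point $r_0$, which is the maximum point of $Y$.

Let $T=X^2-3X+Y-Z=r^3(X/r^2)'$. From \eqref{XYZ},
\[
(rT)'=-X(4X-2X^2+3Z)\le0\quad\text{on }(0,r_0).
\]
So $T\le0$ and $X/r^2$ is nonincreasing there. Hence $X(r_0t)\ge t^2$ for $0<t\le1$, and $w(r_0t)\ge w(r_0)e^{(1-t^2)/2}$.

Integrating \eqref{LE}, we have $r_0w(r_0)=-r_0^2w'(r_0)=\int_0^{r_0}(\pi w^3-\frac34a)r^2dr$. Divide by $r_0w(r_0)$ and use $Z(r_0)\le Y(r_0)/4$ to obtain
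\[
1\ge Y(r_0)\Big(\int_0^1t^2e^{3(1-t^2)/2}dt-\frac1{12}\Big).
\]
The first five terms of the exponential series show that the integral is at least
\[
\tfrac13+\tfrac15+\tfrac3{35}+\tfrac1{35}+\tfrac3{385}=\tfrac{757}{1155}>\tfrac47+\tfrac1{12}.
\]
Hence $Y(r_0)<\frac74$.
\end{proof}

For real $i,j,p,k$ and $m\in C_c^\infty(0,1)$, integration by parts and \eqref{XYZ} give
\begin{equation}\label{ric}
\int_0^1\frac{m'^2}{r^jw^i}\,dr=\int_0^1\frac{Fm^2}{r^{j+2}w^i}\,dr+\int_0^1\frac{\big(m'-(p-kX)m/r\big)^2}{r^jw^i}\,dr,
\end{equation}
where
\[
F=k(X^2-X+Y-Z)+(p-kX)\big(j+1-p+(k-i)X\big).
\]

\begin{proof}[Proof of Lemma \ref{L:gap}]
Expand $\sigma$ in orthonormal spherical harmonics. The form $Q$ is the sum of its values on the components. By the Cauchy--Schwarz inequality, $\|\sigma\|_*^2$ is at most the corresponding sum. So it suffices to treat one component of degree $\ell$, with radial factor $\sigma(r)$. By density, we may assume that this factor lies in $C_c^\infty(0,1)$ and satisfies the same constraints. Test functions have the same angular dependence, and
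\[
\|\nabla f\|^2=\int_0^1w^3\big(r^2f'^2+\ell(\ell+1)f^2\big)dr .
\]
Put $m(r)=\int_0^r\sigma(t)t^{\ell+2}dt$. The multipole expansion of $|x-y|^{-1}$ gives
\begin{equation}\label{Qm}
\tfrac34Q=\int_0^1\frac{m'^2}{r^{2\ell+2}w^2}\,dr-3\pi\int_0^\infty\frac{m^2}{r^{2\ell+2}}\,dr .
\end{equation}
For $\ell\le1$ the constraints say that $m\in C_c^\infty(0,1)$. The last term of \eqref{Qm} is then $\int_0^13Ym^2r^{-2\ell-4}w^{-2}dr$.

\emph{The case $\ell=0$.} Write $m=r^3w^3\phi$. For $(i,j,p,k)=(2,2,3,3)$ we have $F=3Y-3Z$, so \eqref{ric} gives
\[
\tfrac34Q=\int r^4w^4\phi'^2-\tfrac94a\int r^4w^3\phi^2 .
\]
The constraint $\int\sigma|x|^2=0$ says that $\Gamma(r)=\int_0^rt^4w^3\phi\,dt$ lies in $C_c^\infty(0,1)$. For $(i,j,p,k)=(3,4,3,2)$, the second inequality of \eqref{three} gives
\[
F-4Z=4X^2-9X+6+2Y-6Z\ge X^2-3X+3>0 .
\]
So \eqref{ric}, applied to $\Gamma$, yields $\int r^4w^3\phi^2\ge3a\int\Gamma^2r^{-4}w^{-4}$. Since $\int r^4w^3\phi^2=-\int\Gamma\phi'$, the Cauchy--Schwarz inequality gives $\int r^4w^4\phi'^2\ge3a\int r^4w^3\phi^2$. Finally, $\int\sigma fr^2=-\int mf'$ shows that $\|\sigma\|_*^2\le\int r^4w^3\phi^2$. Hence $Q\ge a\|\sigma\|_*^2$.

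\emph{The case $\ell=1$.} Take $(i,j,p,k)=(2,4,4.1,2.4)$; all decimals here are exact. The last two inequalities of \eqref{three} give
\begin{align*}
F-3Y-\tfrac15Z&=1.44X^2-2.92X+3.69-0.6Y-2.6Z\\
&\ge0.14X^2-0.32X+2.39-1.25Y\\
&\ge0.14X^2-0.32X+0.2025>0,
\end{align*}
because $0.32^2=0.1024<0.1134=4\cdot0.14\cdot0.2025$. By \eqref{ric} and \eqref{Qm}, $Q\ge\frac a5\int m^2r^{-4}w^{-3}$. Moreover,
\[
\int\sigma fr^2=-\int mr^{-2}(rf'-f),\qquad(rf'-f)^2\le\tfrac32(r^2f'^2+2f^2).
\]
Thus $\|\sigma\|_*^2\le\frac32\int m^2r^{-4}w^{-3}$, and $Q\ge\frac2{15}a\|\sigma\|_*^2$.

\emph{The case $\ell\ge2$.} The classical Hardy inequality and $Y<\frac74$ give
\[
3\pi\int_0^\infty\frac{m^2}{r^{2\ell+2}}\le\frac{12}{(2\ell+1)^2}\int_0^1\frac{Ym'^2}{r^{2\ell+2}w^2}\le\frac{21}{25}|\sigma|_w^2 .
\]
So $Q\ge\frac{16}{75}|\sigma|_w^2$. Now apply \eqref{ric} to a test function $f$, with $(i,j,p,k)=(-3,-2,0,-1)$. This is allowed because the boundary term $rXw^3f^2$ vanishes at both ends. Here $F=X^2-Y+Z\ge3Z-\frac32Y$, by the first inequality of \eqref{three}. Hence
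\[
\|\nabla f\|^2\ge\int(F+6)w^3f^2\ge\tfrac94a\int r^2w^2f^2 .
\]
Therefore $\|\sigma\|_*^2\le\frac4{9a}|\sigma|_w^2$, and $Q\ge\frac{12}{25}a\|\sigma\|_*^2$.

This proves the first inequality of the lemma. In particular $Q(\sigma)>0$ for nonzero constrained $\sigma$. Since $Q$ differs from $\frac43|\sigma|_w^2$ by a compact form, the second inequality follows.
\end{proof}

\section{Hardy inequalities and embeddings of weighted Sobolev spaces}
Here $w'(1)<0$, so $w$ is comparable to the distance to $\pa B$. All functions are smooth on $\bar B$. Inequalities of this kind are standard, see \cite{JM,HJL}.

\begin{lemma}\label{L:hardy}
For $k\ge0$, $\|f\|_k\lesssim\|\nabla f\|_{k+2}+\|f\|_{k+2}$.
\end{lemma}

\begin{proof}
Integrate $\dv(xw^{k+1}|f|^2)$ over $B$ and use $w-x\cdot\nabla w\gtrsim1$. This gives $\|f\|_k^2\lesssim\int w^{k+1}|f|(|f|+|\nabla f|)$. Apply the Cauchy--Schwarz inequality.
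\end{proof}

\begin{lemma}\label{L:embed}
We have $\|f\|_{H^i(B)}\lesssim\|f\|_{\X^{2i+3}}$ and $\|w^{n/2}\nabla^n\Ro^mf\|_\infty\lesssim\|f\|_{\Y^{n+m+10}}$. Consequently, if $D_i=\nabla^{n_i}\Ro^{m_i}$ and $n=\sum n_i$, then
\begin{equation}\label{prod}
\Big\|\prod_{i=1}^p|D_if_i|\Big\|_{4+n}\lesssim\|f_1\|_{\Y^{|D_1|}}\prod_{i=2}^p\|f_i\|_{\Y^{|D_i|+10}} .
\end{equation}
\end{lemma}

\begin{proof}
Iterating Lemma \ref{L:hardy}, we get
\begin{equation}\label{iter}
\|\nabla^if\|_k\lesssim\sum_{l=i}^j\|\nabla^lf\|_{k+2(j-i)},\qquad k\ge0,\quad j\ge i .
\end{equation}
The choice $k=0$, $j=2i+3$ gives the first inequality. Next let $\varphi=\nabla^n\Ro^mf$. If $n\le2$, use $H^2\subset L^\infty$ and \eqref{iter} for $\varphi$ with $k=0$, $j=10$. If $n\ge3$, the Sobolev inequality on balls of radius $cw(x)$ gives $w^n|\varphi|^2\lesssim\sum_{i\le2}\|\nabla^i\varphi\|_{n+2i-3}^2$. Then use \eqref{iter} with $j=7$. For \eqref{prod}, give the $i$-th factor the weight $w^{n_i/2}$ and estimate it in $L^\infty$, for each $i\ge2$.
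\end{proof}

\begin{lemma}\label{L:interp}
For each $j$ there is $\vartheta\in(0,1)$ such that
\[
\|f\|_{\X^j}\lesssim\|f\|^\vartheta\big(\|\nabla f\|_{\Y^j}+\|f\|\big)^{1-\vartheta}\lesssim\|f\|^\vartheta\|f\|_{\X^{j+1}}^{1-\vartheta}.
\]
Moreover, $\|\nabla f\|_\infty^3\lesssim\|f\|^2\|f\|_{C^9}$.
\end{lemma}

\begin{proof}
Let $L=\|\nabla f\|_{\Y^j}+\|f\|$. Since $|\Ro f|\lesssim|\nabla f|+|f|$, we have $\|f\|_{\Y^j}\lesssim L$. By Lemma \ref{L:hardy}, $\|\nabla^n\Ro^mf\|_{2+n}\lesssim L$ for $n+m\le j$. So for $0<h\le\frac12$ the shell $|x|>1-h$ contributes $O(h^{1/2}L)$ to $\|f\|_{\X^j}$. On the ball $|x|<1-h$ we have $w\gtrsim h$. Interpolation between $L^2$ and $H^{j+1}$ bounds its contribution by $Ch^{-(j+4)/2}\|f\|^{1/(j+1)}L^{j/(j+1)}$. Optimizing in $h$ gives the first claim.

For the second, let $x\in\bar B$ and let $h$ be small. Within distance $2h$ of $x$ there is a ball of radius $h/2$ on which $w\gtrsim h$. Compare $f$ on this ball with its Taylor polynomial of degree $8$ at $x$. Equivalence of norms on polynomials gives $|\nabla f(x)|\lesssim h^{-4}\|f\|+h^8\|f\|_{C^9}$. Choose $h^{12}=c\|f\|/\|f\|_{C^9}$.
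\end{proof}

\begin{lemma}\label{L:hodge}
For vector fields $f$ and $k\ge0$,
\[
\|\nabla f\|_k\le C_0\big(\|\dv f\|_k+\|\curl f\|_k\big)+C_k\big(\|\Ro f\|_k+\|f\|_k\big),
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
For $|x|\ge\frac12$, the divergence, the curl and the angular derivatives determine $\pa_rf$ algebraically. So there the inequality holds pointwise. For $|x|\le\frac12$, apply the identity $\int|\nabla v|^2=\int|\dv v|^2+|\curl v|^2$ to $v=\chi w^{k/2}f$, where $\chi\in C_c^\infty(B)$, $0\le\chi\le1$, and $\chi=1$ for $|x|\le\frac12$.
\end{proof}

\end{document}
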